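\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{remark}
\newtheorem{para}{\bf}[section]
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{prop}[para]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection.\alph{equation}}

\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\Zp}{{\mathbb Z}_p}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbK}{{\mathbb K}}
\newcommand{\bD}{{\bf D}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Ch}{{\rm Ch}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\ini}{{\rm in}}
\newcommand{\gr}{{\rm gr}\,}
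\newcommand{\an}{{\rm an}}
\newcommand{\alg}{{\rm alg}}
\newcommand{\car}{\stackrel{\cong}{\longrightarrow}}

\begin{document}

\title[Locally analytic representations of dimension one]{On the classification of locally analytic representations of $\GL_2(\Qp)$ of canonical dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p\geq 5$. We determine the absolutely irreducible admissible locally analytic representations of $\GL_2(\Qp)$ of canonical dimension one. They are the irreducible principal series and the twists of $\Pi^\an/\Pi^\alg$, where $\Pi$ is the Banach space representation attached to a non-trianguline two-dimensional Galois representation. No invariant norm or integral structure is assumed. The proof begins with a study of characteristic cycles along the Bruhat--Tits tree, which shows that such a representation remains admissible on a non-split torus.
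\end{abstract}

\tableofcontents

\section{Introduction}

Let $L$ be a finite extension of $\Qp$. Schneider and Teitelbaum (\cite{ST1}, \cite{ST2}) attach to a $p$-adic Lie group an abelian category of admissible locally analytic representations over $L$, together with a dimension function, the canonical dimension. For reductive groups there are localization theorems of Beilinson--Bernstein type (\cite{Sch}, \cite{HPSS}, \cite{Ard}), and there is a lower bound of Smith type for the nonzero values of the dimension (\cite{AW}, \cite{Sch}). A principal motive for this theory, expressed in \cite{Sch}, is to understand the irreducible representations, as one does for real groups.

In this paper we consider $G=\GL_2(\Qp)$. An absolutely irreducible admissible representation has a central and an infinitesimal character (\cite{DS}), so its dimension is at most two. In dimension zero one finds only twists of locally algebraic representations. Dimension one is both the value in Smith's bound and the dimension of the flag variety, so this case is the counterpart of the infinite-dimensional Harish-Chandra modules. Our main result is its complete description.

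For an absolutely irreducible two-dimensional representation $\sigma$ of the absolute Galois group of $\Qp$, let $\Pi(\sigma)$ be the unitary Banach space representation attached to it by Colmez (\cite{Co1}). We write $\Pi^\an$ for the locally analytic vectors of a representation $\Pi$, and $\Pi^\alg$ for those which are locally algebraic under $\SL_2(\Qp)$.

\begin{thm}\label{main}
Let $p\geq 5$, and let $V$ be an absolutely topologically irreducible admissible locally analytic representation of $G$ of canonical dimension one. After a finite extension of $L$, one of the following holds.
\begin{itemize}
\item[(i)] $V$ is the locally analytic induction of a character of a Borel subgroup.
\item[(ii)] $V$ is a twist of $\Pi(\sigma)^\an/\Pi(\sigma)^\alg$ by a character of the determinant, where $\sigma$ is not trianguline.
\end{itemize}
\end{thm}

Conversely, the irreducible representations in (i) and all representations in (ii) have dimension one (see \ref{facts}). The theorem says that, in this dimension, the $p$-adic Langlands correspondence accounts for all irreducible locally analytic representations. We do not treat dimension two, where we know of no irreducible example.

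For {\it unitary Banach} representations the analogous statement is due to Pa\v{s}k\=unas and to Colmez--Dospinescu--Pa\v{s}k\=unas (\cite{Pas}, \cite{CDP}), and we use it. On the locally analytic side, Colmez attached representations to all $(\varphi,\Gamma)$-modules of rank two over the Robba ring and found their constituents (\cite{Co2}, \cite{Co3}, \cite{Co4}; see also \cite{LXZ}, \cite{DLB}). These works start from a Galois representation, a $(\varphi,\Gamma)$-module or a Banach space representation. We start from none of them. Nor can one simply look for an invariant norm on $V$: in case (ii) there is none if $\Pi(\sigma)^\alg\neq 0$.

\vskip8pt

The proof has three steps. Let $M$ be the strong dual of $V$. Completing $M$ with independent radii along the two root groups and the diagonal torus gives a family of algebraic curves over $\overline{\bbF}_p$, the characteristic cycles. In section \ref{sect-cycles} we follow their degrees along an edge of the Bruhat--Tits tree. The periodicity coming from ${\rm diag}(p,1)$ gives one inequality between these degrees, and the symmetry under $\SL_2(\Fp)$ gives the opposite one. Equality forces the cycles, for suitable radii, to consist of $\Fp$-rational nilpotent lines.

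In section \ref{sect-micro} we microlocalize along these lines and glue along the tree. This proves a $p$-adic analogue of the admissibility of Harish-Chandra modules under ${\rm SO}(2)$.

\begin{thm}\label{torus}
Let $V$ be as in Theorem \ref{main}, and let $H\cong\Zp$ be a sufficiently small open subgroup of an unramified non-split torus of $\SL_2(\Qp)$. After a finite extension of $L$, the dual of $V$ is free of finite rank over the distribution algebra $D(H)$.
\end{thm}

The construction also yields an action of $G$ on the dual vector bundle $\check M$. In sections \ref{sect-dual} and \ref{sect-bounded} we show that, apart from the principal series, $M$ or $\check M$ contains a nonzero vector with bounded $G$-orbit. The finiteness theorems of \cite{Pas} turn such a vector into an admissible unitary Banach representation. The classification follows in section \ref{sect-final}.

\vskip8pt

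Several ideas come from earlier work. Symbols of the Casimir element were used to bound the dimension of Banach representations in \cite{DPS} and \cite{Sor}, and finiteness over a torus was used in \cite{Din} to prove finite length of their locally analytic vectors. These arguments require an integral lattice. Our family of radii is modelled on the filtrations of Moy and Prasad (\cite{MP}), and Lemma \ref{groebner} adapts a standard fact about Gr\"obner fans (\cite{MS}, Ch.~2). The space $\bD$ of section \ref{sect-micro} and its duality imitate Colmez's sheaf $\Delta\boxtimes{\bf P}^1$.

\section{Preliminaries on distribution algebras}

\begin{para}
Throughout, $p\geq 5$ and $K=\GL_2(\Zp)$. Let $e,h,f$ be the standard basis of $\frg=\mathfrak{sl}_2(L)$, and put $n(c)=\exp(ce)$ and $a={\rm diag}(p,1)$. Let $o_L$, $\pi$ and $\bbF$ be the integers, a uniformizer and the residue field of $L$. We enlarge $L$ whenever convenient, and we assume $\mathbb{Q}_{p^2}\subset L$. {\it Irreducible} means absolutely topologically irreducible. We work with the strong duals of admissible representations, that is, with coadmissible $D(G)$-modules, and their submodules are understood to be closed.

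Up to the end of section \ref{sect-bounded}, $M$ is an irreducible module of dimension one. By \cite{DS}, the centre of $G$ and the Casimir element $h^2+2h+4fe$ act by scalars. After a twist we assume that the central character is unitary. The module $M$ is coadmissible of dimension one for every compact open subgroup of $\SL_2(\Qp)$.
\end{para}

\begin{para}\label{norms}
Let $\kappa$ be a large integer and $k=\kappa+3$. Let $U$ be the principal congruence subgroup of level $p^\kappa$ in $\SL_2(\Zp)$, and put
$$X=\exp(p^\kappa e)-1,\qquad Z=\exp(p^\kappa h)-1,\qquad Y=\exp(p^\kappa f)-1.$$
The algebra $D(U)$ consists of the series $\sum c_\alpha X^{\alpha_1}Z^{\alpha_2}Y^{\alpha_3}$ which converge on the open unit polydisc.

For real $s\geq\kappa$, let $\rho(s)<1$ be the radius at which the Gauss norm of $p^{-\kappa}\log(1+T)$ equals $p^{s-1/(p-1)}$. The function $\log_p\rho$ is increasing and piecewise linear with rational coefficients, its breaks are at the integers, and $\rho(s+1)^p=\rho(s)$. The number $\rho(k+3)$ is independent of $\kappa$, and we assume $|\pi|>\rho(k+3)$.

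For $s=(s_1,s_2,s_3)\in[k-2,k+3]^3$, let $\|\cdot\|_s$ be the Gauss norm with radii $\rho(s_1),\rho(s_2),\rho(s_3)$, and let $A_s$ be the completion of $D(U)$. Reordering a monomial only introduces terms involving some $g-1$ with $g\in[U,U]\subset U^{p^\kappa}$. The norm of such an element tends to zero as $\kappa\to\infty$. Hence, for large $\kappa$, the Gauss norms with radii in $[\rho(k-2),|\pi|]$ are multiplicative and satisfy
\begin{equation}\label{comm}
\|AB-BA\|\leq p^{-1}\|A\|\,\|B\|
\end{equation}
(compare \cite{ST2}, \S4). The same holds for any ordered basis of $U$. The graded ring of $A_s$ is the polynomial ring over $\gr L=\bbF[\pi^{\pm1}]$ in the symbols $x,z,y$ of $X,Z,Y$.

When speaking of varieties we put $\pi=1$ and extend scalars to $\overline{\bbF}_p$. If $s_1$ is not an integer, the symbol of $e=p^{-\kappa}\log(1+X)$ is a multiple of a power of $x$. If $s_1$ is an integer, it is a multiple of $(x-x^p)^q$ after a rescaling of $x$, where $q$ is a power of $p$. Just below that integer it is a multiple of $x^q$, and just above it of $x^{pq}$. The same applies to $h$ and $f$.
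\end{para}

\begin{para}
Let $\Lambda=o_L[[X/\pi,Z/\pi,Y/\pi]]$, a noetherian subring of every $A_s$. Choose a presentation
$$\Lambda[1/p]\otimes_{D(U)}M=(\Lambda^b/\cK)[1/p].$$
The graded ring of $\Lambda$ for $\|\cdot\|_s$ is a polynomial ring in four variables. Let $\ini_s\cK$ be the graded module of symbols of elements of $\cK$. Putting $\pi=1$ in $(\gr\Lambda)^b/\ini_s\cK$ gives a finitely generated $\bbF[x,z,y]$-module. We denote its support by $\Ch(s)\subset{\mathbb A}^3$ and its one-dimensional cycle by $\cC(s)$.

For rational $s$, these are the characteristic variety and cycle of the finitely generated $A_s$-module $M(s)=A_s\otimes_{D(U)}M$, so they do not depend on the presentation. By \cite{ST2}, \S8, we may take $\kappa$ so large that $\dim\Ch(r,r,r)=1$ for rational $r\geq k$.
\end{para}

\begin{lemma}\label{groebner}
For every real $s$, and all $s'$ close to $s$, one has $\ini_{s'}\cK=\ini_{s'}(\ini_s\cK)$.
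\end{lemma}
\begin{proof}
The module $\ini_s\cK$ is homogeneous for a positive grading, so it has a finite homogeneous universal Gr\"obner basis. Lift this to elements $F_i\in\cK$. For $s'$ close to $s$ we have $\ini_{s'}F_i=\ini_{s'}\ini_sF_i$.

Every element of $\Lambda^b$ has a unique expansion in the monomials in $\pi,X/\pi,Z/\pi,Y/\pi$ with Teichm\"uller coefficients. Order these monomials by $\|\cdot\|_{s'}$, breaking ties by a monomial order. Division by the $F_i$ converges in the complete local ring $\Lambda$. If $F\in\cK$, its remainder $R$ lies in $\cK$, and no monomial of $R$ is divisible by the leading monomial of an $F_i$. But if $R\neq0$, the leading monomial of $\ini_sR\in\ini_s\cK$ is so divisible. Hence $R=0$, and the $\ini_{s'}F_i$ generate $\ini_{s'}\cK$. They also generate $\ini_{s'}\ini_s\cK$.
\end{proof}

\begin{para}\label{degen}
We use the lemma in the following geometric form (\cite{MS}, Ch.~2). Let $\bbK$ be the field of Hahn series over $\overline{\bbF}_p$ with real exponents. For $s'$ close to $s$, put $R_i=\rho(s_i')/\rho(s_i)$. Then $\Ch(s')$ is obtained by taking the $\bbK$-points of $\Ch(s)$ in the box
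$$|x|\leq R_1,\qquad |z|\leq R_2,\qquad |y|\leq R_3,$$
rescaling this box to the unit box, and reducing. This is a flat degeneration, and it has three consequences.

First, $\dim\Ch(s')\leq\dim\Ch(s)$, with equality if all $R_i>1$. Moving along a segment to a larger diagonal point, we see that $\dim\Ch(s)\leq1$ whenever all $s_i<k+3$.

Second, $\cC(s')$ is the specialization of $\cC(s)$. In particular, the degree of the function $x$ on $\cC(s')$ is the number of $\bbK$-points of $\cC(s)$ in the box, counted with multiplicity, at which $x$ takes a given general value of absolute value $R_1$.

Third, $\ini_{s'}\cK=\ini_s\cK$ if $s'$ is close to $s$ and lies in the smallest rational affine subspace containing $s$. Statements about $\Ch(s)$ may therefore be checked at rational points.
\end{para}

\begin{para}\label{symm}
The group $K$ normalizes $U$ and preserves the diagonal norms. It acts on the linear forms in $x,z,y$ through its adjoint action on $\mathfrak{sl}_2(\Fp)$, and $\cC(r,r,r)$ is stable under $K$. The element $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ exchanges $X$ and $Y$. Hence $\cC(s_3,s_2,s_1)$ is the image of $\cC(s_1,s_2,s_3)$ under the reflection $(x,z,y)\mapsto(y,-z,x)$.

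Let $U'\subset U$ be the subgroup obtained by replacing $\exp(p^\kappa e)$ by its $p$-th power. Its first coordinate $X'=(1+X)^p-1$ has symbol $x^p$. If $A_s'$ is the closure of $D(U')$ in $A_s$, then $A_s=A'_s\otimes_{D(U')}D(U)$. Passing to $U'$ therefore leaves $M(s)$ unchanged, and replaces its cycle by the direct image under $(x,z,y)\mapsto(x^p,z,y)$. The element $aw$ normalizes $U'$ and exchanges $X'$ and $Y$. It follows that
\begin{equation}\label{AL}
\text{the direct images of }\cC(s_1,s_2,s_3)\text{ and }\cC(s_3+1,s_2,s_1-1)
\end{equation}
correspond under the reflection. Likewise, $a$ induces $M(s_1,s_2,s_3)\cong M(s_1+1,s_2,s_3-1)$.
\end{para}

\section{Characteristic cycles along the tree}\label{sect-cycles}

Put $s(r,\tau)=(r+\tau,r,r-\tau)$. One should think of $\tau\in[0,1]$ as a point on an edge of the tree, and of $r$ as a depth. The cone $z^2+4xy=0$ contains $p+1$ lines defined over $\Fp$, which we call the {\it rational lines}. The $x$-axis and the $y$-axis are among them.

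\begin{thm}\label{gap}
There is an $\varepsilon\in(0,1/2)$ such that the following holds for $k<r<k+\varepsilon$.
\begin{itemize}
\item[(i)] $\Ch(r,r,r)$ is contained in the union of the rational lines.
\item[(ii)] For $0<\tau<1$, the variety $\Ch(s(r,\tau))$ is contained in the union of the $x$-axis and the $y$-axis.
\end{itemize}
\end{thm}

\begin{para}
We first work at the integer depth $k$, and write $\cC_\tau=\cC(s(k,\tau))$. At every point $s(r,\tau)$, the symbol of the Casimir element is $\bar h^2+4\bar e\bar f$, where bars denote symbols. This symbol vanishes on $\Ch(s(r,\tau))$. After a common rescaling of the coordinates, we obtain
\begin{align}
(z-z^p)^2+4(x-x^p)(y-y^p)&=0&&\text{on }\cC_0,\label{cas0}\\
(z-z^p)^2+c\,x^py&=0&&\text{on }\cC_\tau\text{ for }0<\tau<1,\label{cas1}
\end{align}
where $c\neq0$.

A {\it place} $P$ of $\cC_\tau$ is a point of the smooth projective model of one of its components. For a polynomial $\phi$, let $\omega_P(\phi)$ be $-{\rm ord}_P(\phi)$ times the multiplicity of that component. We write $\omega^\pm=\max(\pm\omega,0)$. The degree of $\phi$ on $\cC_\tau$ is $d_\tau(\phi)=\sum_P\omega_P(\phi)^+$. The symbol $\sum'$ denotes a sum over the poles of $z$. By (\ref{cas0}) and (\ref{cas1}), neither $x$ nor $y$ vanishes identically on a component on which $z$ has a pole.

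By Lemma \ref{groebner} and compactness, $\cC_\tau$ is locally constant in $\tau$ outside finitely many rational points. Where it is locally constant in $(0,1)$, it is stable under $(x,z,y)\mapsto(\lambda x,z,\lambda^{-p}y)$, and then (\ref{cas1}) gives $d_\tau(z)=0$. We write $d_{\tau-}$ and $d_{\tau+}$ for the one-sided limits.
\end{para}

\begin{lemma}\label{flow}
One has
$$(p-1)\,d_0(x)\ \geq\ p\,d_0(z)+p\sum_{0<\tau<1}d_\tau(z).$$
If equality holds, then $y$ vanishes at each pole of $x$ on $\cC_0$ at which $z$ is regular.
\end{lemma}
\begin{proof}
Let $0\leq\tau<1$. We compute $d_{\tau-}(x)$ by \ref{degen}, with $R_1<R_2=1<R_3$. The points to be counted lie near the zeros of $x$. The condition $|z|\leq1$ says that $z$ is regular at that zero, and the condition $|y|\leq R_3$ then follows from the Casimir equation. For $d_{\tau+}(x)$, the points lie near poles of $x$ at which $z$ is regular and $y$ vanishes. Thus
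\begin{equation}\label{wall}
d_{\tau-}(x)=d_\tau(x)-{\sum}'\omega_P(x)^-,\qquad
d_{\tau+}(x)\leq d_\tau(x)-{\sum}'\omega_P(x)^+ .
\end{equation}

For $0<\tau<1$, put $\Omega_\tau(\phi)=\sum'\omega_P(\phi)$. Then (\ref{wall}) gives $d_{\tau-}(x)-d_{\tau+}(x)\geq\Omega_\tau(x)$. By (\ref{cas1}) we have $p\,\Omega_\tau(x)+\Omega_\tau(y)=2p\,d_\tau(z)$, and by (\ref{AL}) we have $\Omega_\tau(y)=p\,\Omega_{1-\tau}(x)$. Hence $\Omega_\tau(x)+\Omega_{1-\tau}(x)=2d_\tau(z)$. Summing along the edge gives
$$d_{0+}(x)-d_{1-}(x)\ \geq\ \mu:=\sum_{0<\tau<1}d_\tau(z).$$
The symmetries of \ref{symm} also give $p\,d_{1-}(x)=d_{0+}(y)=d_{0-}(x)$. Combining these facts with (\ref{wall}) at $\tau=0$, we obtain
$$(p-1)\,d_0(x)\ \geq\ p\mu+{\sum}'\big(p\,\omega_P(x)^+-\omega_P(x)^-\big)\ \geq\ p\mu+{\sum}'\omega_P(x-x^p),$$
with sums on $\cC_0$. By the symmetry $w$, the last sum equals $\sum'\omega_P(y-y^p)$. By (\ref{cas0}), these two sums add up to $2p\,d_0(z)$. This proves the inequality.

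If equality holds, then the second relation in (\ref{wall}) is an equality at $\tau=0$. This gives the last assertion.
\end{proof}

At a place of $\cC_0$ where some coordinate has a pole, the leading coefficient of $(x,z,y)$ spans a line. By (\ref{cas0}) this line lies in the cone $z^2+4xy=0$. We call it the {\it direction} of the pole.

\begin{lemma}\label{average}
One has $p\,d_0(z)\geq(p-1)\,d_0(x)$. If equality holds, then every pole of $\cC_0$ has rational direction, and $z$ is regular at each pole whose direction is the $x$-axis.
\end{lemma}
\begin{proof}
Up to scalars, the $K$-conjugates of $x$ are $p+1$ linear forms $x_\ell$, indexed by the rational lines. On the cone, $x_\ell$ vanishes only on $\ell$. The conjugates of $z$ are $p(p+1)/2$ forms $z_{\ell\ell'}$, indexed by pairs of distinct rational lines, and $z_{\ell\ell'}$ vanishes on the cone exactly on $\ell\cup\ell'$. Since $\cC_0$ is $K$-stable, we may compute $p\,d_0(z)-(p-1)d_0(x)$ by averaging over these conjugates.

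Consider a pole $P$, and let $m>0$ be the maximum of $\omega_P$ on linear forms. If its direction is not rational, all the forms above have $\omega_P=m$. The contribution of $P$ is then $m>0$.

Suppose that its direction is a rational line $\ell$. Put $m_0=\omega_P(x_\ell)^+$ and $m_{\ell'}=\omega_P(z_{\ell\ell'})^+$ for the $p$ lines $\ell'\neq\ell$. All remaining forms have $\omega_P=m$, so the contribution of $P$ is
$$\frac{2\big(\binom p2m+\sum_{\ell'}m_{\ell'}\big)-(p-1)(pm+m_0)}{p+1}
=\frac{2\sum_{\ell'}m_{\ell'}-(p-1)m_0}{p+1}.$$
If $m_0>0$, the conjugates of (\ref{cas0}) give $2m_{\ell'}=m+m_0$. Thus $m_{\ell'}\geq m_0$ in all cases. The contribution is therefore at least $\sum_{\ell'}m_{\ell'}/(p+1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Equality must hold in both lemmas. We deduce three facts.
\begin{itemize}
\item[(a)] For $0<\tau<1$, the function $z$ has no pole on $\cC_\tau$.
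\item[(b)] Every pole of $\cC_0$ has rational direction.
\item[(c)] At a pole of $\cC_0$ whose direction is the $x$-axis, $z$ is regular and $y$ vanishes. The symmetric statement holds for the $y$-axis.
\end{itemize}
At all other poles of $\cC_0$, the three coordinates have poles of the same order.

Assertion (i) follows from (b) and \ref{degen}, applied with $R_1=R_2=R_3>1$. For (ii) we may assume $\tau\leq1/2$, by (\ref{AL}). By compactness, we can choose $\varepsilon$ so that \ref{degen} describes each $\Ch(s(r,\tau))$ in terms of some $\Ch(s(k,\tau_0))$, with $\tau_0=0$ whenever $\tau\leq\varepsilon$. In this description $R_2>1$.

A point with $z\neq0$ would come from a $\bbK$-point with $|z|=R_2$, which lies near a pole of $z$. By (a) we would have $\tau_0=0$, and by (c) we would have $|y|=|z|$. This is impossible, since $R_3<R_2$. Hence $z=0$ on $\Ch(s(r,\tau))$, and the Casimir equation gives $\bar e\bar f=0$.

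If $r-\tau$ is not an integer, this says that $xy=0$. If $r-\tau=k$, then $\tau_0=0$ and $R_1>R_3=1$. A point with $x\neq0$ then comes from a pole of $x$ at which $y$ is regular. Its direction is the $x$-axis, so $y=0$ by (c).
\end{proof}

\section{Microlocalization}\label{sect-micro}

\begin{para}\label{annuli}
For a closed interval $I$ with rational end points, let $\cO(I)$ be the ring of analytic functions on the annulus of radii $\rho(I)$. Let $(g,g',g'')$ be an ordered basis of $U$, and put $u=g-1$, $b'=g'-1$ and $b''=g''-1$. Let $A(I,s_2,s_3)$ be the Banach space of series
$$\sum\phi_{ij}(u)\,b'^{\,i}\,b''^{\,j},\qquad \phi_{ij}\in\cO(I),\qquad |\phi_{ij}|\,\rho(s_2)^i\rho(s_3)^j\to0.$$
The rule $Au^{-1}=\sum_{i\geq0}u^{-1-i}{\rm ad}(u)^i(A)$ makes it a Banach algebra satisfying (\ref{comm}); compare Schneider's appendix to \cite{Zab}.

Let $M(I,s_2,s_3)$ be the quotient of $A(I,s_2,s_3)^b$ by the closed submodule generated by $\cK$. It is universal for $D(U)$-linear maps from $M$ to Banach $A(I,s_2,s_3)$-modules. The elements $u^{-i}m$ with $m\in M$ are dense in it. The remarks of \ref{symm} on $U'$ and $a$ apply to these modules as well.

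Unless stated otherwise, $(u,b',b'')=(X,Z,Y)$. We call $g\in U$ {\it transversal} if the coefficient of $e$ in $p^{-\kappa}\log g$ is a unit. If $s_2,s_3<\min I$, then $g-1$ and $X$ have proportional symbols for transversal $g$. Replacing $X$ by $g-1$ then changes neither the algebra nor the module.
\end{para}

\begin{lemma}\label{spectral}
{\rm (i)} Fix $s$, and assume that $s$ is diagonal if the basis is not the standard one. Let $F$ be a polynomial in $u^{\pm1},b',b''$ whose symbol vanishes on $\Ch(s)\cap\{\bar u\neq0\}$. There is a $\theta<1$ such that $F$ has spectral radius at most $\theta\|F\|_s$ on $M(I,s_2',s_3')$, whenever $I$ is close to $\{s_1\}$ and $(s_2',s_3')$ is close to $(s_2,s_3)$.

{\rm (ii)} Let $s_i'\leq s_i$. Suppose that $b'$ and $b''$ have spectral radii less than $\rho(s_2')$ and $\rho(s_3')$ on $M(I,s_2,s_3)$. Then this module equals $M(I,s_2',s_3')$, it is finite over $\cO(I)$, and its formation commutes with shrinking $I$.
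\end{lemma}
\begin{proof}
(i) A power of $\bar u\bar F$ kills the graded module. Hence, for some $n$ and each standard generator $m_i$, there is a relation $F^nm_i=\sum_j A_{ij}m_j$ with $A_{ij}\in\bigcup_\nu u^{-\nu}\Lambda[1/p]$ and $\|A_{ij}\|_s<\|F\|_s^n$. These strict inequalities persist for nearby radii. By (\ref{comm}), they bound the operator norm of $F^n$ for the quotient norm.

(ii) The series in $A(I,s_2',s_3')$ converge on the module, so the first claim follows from the universal property. Over $\cO(I)$, the module is a quotient of the topologically free module on the normalized monomials $b'^{\,i}b''^{\,j}m_l$. The images of these monomials tend to zero, so finitely many of them generate. The last claim follows from $A(I',s_2,s_3)=\cO(I')\widehat\otimes_{\cO(I)}A(I,s_2,s_3)$.
\end{proof}

\begin{para}\label{sheafW}
Let $k<s_1<k+1+\varepsilon$. Choose $r\in(k,k+\varepsilon)$ with $r<s_1<r+1$. By Theorem \ref{gap}(ii), Lemma \ref{spectral}(i) applies to $Z$ and $Y$ at the point $(s_1,r,2r-s_1)$. So, for small intervals $I$ near $s_1$, the modules
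$$W(I)=M(I,r,2r-s_1)$$
are finite over $\cO(I)$, and they do not change if the last two parameters are perturbed. The possible values of $r$ form an interval, so the germ at $s_1$ is independent of $r$. The identifications are unique by density. We obtain a coherent sheaf $W$ on the annulus with parameters $(k,k+1+\varepsilon)$. Any $g-1$ with $g$ transversal may serve as the coordinate.

Let $v_0$ be the vertex of the tree fixed by $K$, and let $\eta_0$ be the oriented edge from $v_0$ to $av_0$. The stabilizer of $\eta_0$ is the product of the centre and the Iwahori group $K\cap aKa^{-1}$. This group normalizes $U$. It preserves $\|\cdot\|_s$ when $0<s_1-s_2<1$ and $0<s_2-s_3<1$, as one checks on $X,Z,Y$ using $\rho(s+1)^p=\rho(s)$. It also preserves transversality. Hence it acts on $W$.

For $\eta=g\eta_0$, let $W_\eta$ be the sheaf $W$ equipped with the map $M\to W$, $m\mapsto g^{-1}m$. Up to canonical isomorphism, it depends only on $\eta$. We identify the rational lines with the edges starting at $v_0$, so that the $x$-axis corresponds to $\eta_0$.
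\end{para}

\begin{lemma}\label{vertex}
Fix a rational $t\in(k,k+\varepsilon)$ and an ordered basis $(g,g',g'')$ of $U$. Suppose that $I$ is close to $\{t\}$, and that $s_2,s_3\geq\max I$ are close to $t$. For this basis,
$$M(I,s_2,s_3)\car\bigoplus_\eta W_\eta(I),$$
where $\eta$ runs through the rational lines on which $\bar u$ does not vanish.
\end{lemma}
\begin{proof}
Denote the left side by $N$, and put $\xi'=u^{-1}b'$ and $\xi''=u^{-1}b''$. By Theorem \ref{gap}(i) and Lemma \ref{spectral}(i), the operators $\xi'^{\,p}-\xi'$ and $\xi''^{\,p}-\xi''$ have spectral radius at most some $\theta<1$ on $N$, uniformly in the parameters. Hensel's lemma splits $N$ according to the residue of $\xi'$ in $\Fp$. The summands are submodules, because ${\rm ad}(\xi')$ has norm less than one on the algebra. We split them again by $\xi''$.

The summands are thus indexed by the $\Fp$-rational one-dimensional subspaces on which $\bar u\neq0$. Lemma \ref{spectral}(i), applied to the equation of the cone, shows that only the rational lines $\eta$ of that cone can occur.

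After conjugating by $K$, consider $\eta=\eta_0$. Then $g$ is transversal. On the summand $N_\eta$, the operators $u^{-1}Z$ and $u^{-1}Y$ have residue zero. By (\ref{comm}), $Z$ and $Y$ have spectral radius at most $\theta'\rho(t)$ there, with $\theta'<1$ independent of the parameters. So $N_\eta$ is a module over the algebra defining $W(I)$, if we take $r<t$ close to $t$ and $I$ small. Conversely, $W(I)$ is a module over the algebra defining $N$, and $\xi',\xi''$ have on it the residues belonging to $\eta$. The two universal properties give mutually inverse maps between $N_\eta$ and $W(I)$.
\end{proof}

\begin{para}\label{circle}
Fix $t$ as in the lemma, and a sufficiently small interval $I_0=[t',t]$. Choose a rational point $s=(t_0,s_2,s_3)$ such that $t<t_0<k+1$, the module $W^\partial:=W([t_0,t_0])$ equals $M([t_0,t_0],s_2,s_3)$, and $\ini_s\cK$ is generated by monomials. This is possible by \ref{degen}: the last property holds when $1$ and the coordinates of $s$ are linearly independent over $\mathbb Q$, and hence at nearby points. Put $\rho=\rho(t_0)$.

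For the quotient norm, $\gr W^\partial$ is the localization of $\gr M(s)$ at $x$. It is multigraded and supported on the $x$-axis, so it is free over $\gr L[x^{\pm1}]$. Consequently
\begin{equation}\label{mult}
\|A\xi\|=\|A\|\,\|\xi\|\quad\text{for }\xi\in W^\partial,\text{ if the symbol of }A\text{ lies in }\gr L[x^{\pm1}].
\end{equation}
This applies to $A=e$, and to $A=\phi(g-1)$ for transversal $g$. We replace the norm by the maximum of its finitely many translates under the Iwahori group, which preserves (\ref{mult}). By transport we obtain a norm on each $W_\eta^\partial$, and a seminorm $\|\cdot\|_\eta$ on $M$. They satisfy $\|gm\|_{g\eta}=\|m\|_\eta$.
\end{para}

\begin{para}\label{gluing}
Choose $\mathfrak x\in\mathfrak{sl}_2(\Zp)$ whose characteristic polynomial is irreducible modulo $p$. From now on,
$$\gamma=\exp(p^\kappa\mathfrak x),\qquad H=\gamma^{\Zp},\qquad u=\gamma-1,\qquad \cO=D(H).$$
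Thus $\cO$ is the ring of analytic functions on the open unit disc with coordinate $u$. The symbol $\bar u$ vanishes on no rational line. Hence $M(t,t,t)$ is finite over the ring of the disc $|u|\leq\rho(t)$, and it has positive rank.

Call an edge {\it outward} if it points away from $v_0$, and {\it inward} otherwise. Let $E_j$ be the set of outward edges starting at distance $j$ from $v_0$. An edge of $E_j$ is $g\eta_0$ with $g\in Ka^j$, and $g^{-1}\gamma^{p^j}g\in U$ is transversal. The group $H$ acts on $\bigoplus_{\eta\in E_j}W_\eta$. This sum is therefore a coherent sheaf on the annulus
$$\rho(t'+j)\leq|u|\leq\rho(t+1+j).$$

Lemma \ref{vertex}, with $g=\gamma$, identifies the restriction of $M(t,t,t)$ to $I_0$ with $\bigoplus_{\eta\in E_0}W_\eta(I_0)$. Next, $a^{-1}$ identifies $W(I_0+1)$ with $M(I_0,r,2r-t)$, where $r>t$ may be taken close to $t$. The lemma for the standard basis then gives
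$$W_\eta(I_0+1)\car\bigoplus_{\eta'}W_{\eta'}(I_0),$$
where $\eta'$ runs through the $p$ edges which continue $\eta$. These isomorphisms are compatible with the maps from $M$. By density, they are equivariant.

Gluing gives a coherent sheaf on the open unit disc. Let $\cM$ be its quotient by the torsion subsheaf, a vector bundle of positive rank. On the circle of radius $\rho_j:=\rho^{1/p^j}$, its sections are $\bigoplus_{\eta\in E_j}W^\partial_\eta$, which is torsion-free by (\ref{mult}). A section of the glued sheaf is torsion if and only if it vanishes on one, or equivalently on all, of these circles.

The Lie algebra acts on $\cM$. It has a basis $\log\gamma,E_+,E_-$ with $E_\pm\gamma=c^{\pm1}\gamma E_\pm$, where $c\equiv1\bmod p$. By continuity,
\begin{equation}\label{semilinear}
E_\pm\,\phi(\gamma)=\phi(c^{\pm1}\gamma)\,E_\pm
\end{equation}
for every analytic function $\phi$ on one of our discs or annuli.
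\end{para}

\begin{thm}\label{free}
The natural map $M\to\Gamma(\cM)$ is a topological isomorphism. In particular, $M$ is free of finite rank over $\cO$, and Theorem \ref{torus} holds.
\end{thm}
\begin{proof}
The kernel consists of those $m$ with $\|m\|_\eta=0$ for all but finitely many outward edges. An element of $G$ takes all but finitely many outward edges to outward edges. So the kernel is a closed $G$-stable subspace. It is proper, since $M$ has dense image in $M(t,t,t)$. Hence it is zero.

The space $\Gamma(\cM)$ is free of finite rank over $\cO$ (\cite{Laz}). The group $U$ acts on it. On each of the Banach spaces used in the gluing, an open subgroup acts analytically. Thus $\Gamma(\cM)$ is a finitely generated Fr\'echet $D(U)$-module. It is a quotient of a finite free module by a closed submodule, so it is coadmissible (\cite{ST2}, \S3). Therefore $M$ is a closed submodule, and $M=\Gamma(\cM')$ for a coherent subsheaf $\cM'\subset\cM$. By (\ref{semilinear}), this subsheaf is stable under $\frg$.

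We have $\cM'=\cM$ on the disc $|u|\leq\rho(t)$, by density. So the sections of $\cM/\cM'$ on any closed annulus form a finite-dimensional $\frg$-module $Q$. On a small annulus, $Q$ is a quotient of some $\bigoplus_\eta W_\eta(I)$.

Every continuous $\frg$-linear map from $M$ to a finite-dimensional module is zero. Otherwise the dual of $M$ would contain a nonzero $\frg$-finite vector. Because of the infinitesimal character, such vectors form a closed $G$-stable subspace. By irreducibility, an ideal of finite codimension in $U(\frg)$ would kill $M$, contradicting $\dim M=1$.

Hence each composite $M\to W_\eta(I)\to Q$ is zero. By the density in \ref{annuli}, so is $W_\eta(I)\to Q$. Thus $Q=0$.
\end{proof}

\begin{para}\label{bigD}
Let $\cR$ be the Robba ring of the disc, and put $\bD=\cR\otimes_\cO M$. An element of $\bD$ is a compatible family of sections of the $W_\eta$, modulo torsion, for all but finitely many outward edges. Hence $G$ acts continuously on $\bD$, extending its action on the closed subspace $M$.

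The sets of ends lying beyond the various edges $\eta$ form a basis of the topology of ${\bf P}^1(\Qp)$. The decomposition by edges gives a continuous projector $\Res_\eta$ of $\bD$ for each of these sets. We have $g\Res_\eta g^{-1}=\Res_{g\eta}$. Thus $\bD$ is the space of global sections of a $G$-equivariant sheaf on ${\bf P}^1(\Qp)$.
\end{para}

\section{Duality and norms}\label{sect-dual}

\begin{para}
Put $\check M=\Hom_\cO(M,\cO)$, and write $\langle\ ,\ \rangle$ for the $\cO$-valued pairing. The residue pairing on $\cR$ identifies $\check\bD=\cR\otimes_\cO\check M$ with the continuous dual of $\bD$, and $\check M$ with the annihilator of $M$. So $G$ and the $\Res_\eta$ act on $\check\bD$, and $G$ preserves $\check M$. The contragredient action of $H$ differs from the $\cO$-module structure by $\gamma\mapsto\gamma^{-1}$. This involution preserves all Gauss norms, and we suppress it.

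Let $\cO_j$ and $\cO_j^\partial$ be the rings of the closed disc and of the circle of radius $\rho_j$, with Gauss norm $|\cdot|_j$. For $N=M$ or $N=\check M$, put $N_j=\cO_j\otimes_\cO N$, and let $\check N$ be the other one of the two modules. The quotient
$$\bD/M=\varinjlim_j\ (\cO_j^\partial\otimes_\cO M)/M_j$$
is a locally analytic representation with dual $\check M$. As $\check M$ is finitely generated over $\cO$, it is a coadmissible $D(G)$-module. Its central character is unitary.

For $\check m\in\check M$ and $\eta\in E_j$, let $\|\check m\|_\eta$ be the norm of the linear form induced by $\check m$ on the summand $W_\eta^\partial$ of $\cO_j^\partial\otimes M$. Sections over the whole outer annulus, supported on the edges beyond $\eta$, are dense in $W^\partial_\eta$. Hence $\|\check m\|_{g\eta_0}=\|g^{-1}\check m\|_{\eta_0}$ for outward $g\eta_0$. We use this formula as the definition for all edges.

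On either module $N$, we have $\|m\|_\eta=0$ if and only if $\Res_\eta m=0$. Put
$$|m|_j=\max_{\eta\in E_j}\|m\|_\eta .$$
This norm extends to $N_j$ and defines its Banach topology. The norms $|\cdot|_j$ define the topology of $N$. The maps $N_{j+1}\to N_j$ are compact, so bounded subsets of $N$ are relatively compact.
\end{para}

\begin{prop}\label{uniform}
There is a constant $C$, independent of $j$, with the following properties for $N=M$ and $N=\check M$.
\begin{itemize}
\item[(i)] $|\phi m|_j\leq C|\phi|_j|m|_j$ and $|\langle\check m,m\rangle|_j\leq C|\check m|_j|m|_j$ for $\phi\in\cO_j$, $m\in N_j$ and $\check m\in\check N_j$.
\item[(ii)] There are dual $\cO_j$-bases $(m_i)$ of $N_j$ and $(\check m_i)$ of $\check N_j$ with $|m_i|_j|\check m_i|_j\leq C$.
\item[(iii)] $|m|_j\leq C|m|_{j+1}$ for $m\in N_{j+1}$.
\end{itemize}
\end{prop}
\begin{proof}
Put $u_j=\gamma^{p^j}-1$. By (\ref{mult}), the norm $|\cdot|_j$ on $\cO_j^\partial\otimes M$ is multiplicative over the ring of the circle $|u_j|=\rho$. The elements $u^i$ with $0\leq i<p^j$ are an orthogonal basis of $\cO_j^\partial$ over that ring. Their Gauss norms lie in $[\rho,1]$, and they act with operator norm at most one. So $|\phi m|_j\leq\rho^{-1}|\phi|_j|m|_j$, even for $\phi$ in the fraction field of $\cO_j^\partial$. Hence
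$$|m|_j'=\sup_{\phi\neq0}|\phi m|_j/|\phi|_j$$
is a norm which is multiplicative over that field, and which differs from $|\cdot|_j$ by a factor of at most $\rho^{-1}$.

The graded module of $(M_j,|\cdot|_j')$ is finitely generated and torsion-free over the graded principal ideal domain $\gr L[\bar u]$. So it is free, and $M_j$ has an orthogonal basis. The residue form on $\cO_j^\partial$ has norm $\rho_j\in[\rho,1]$. Thus $|\cdot|_j$ on $\check M_j$ is uniformly equivalent to the dual norm of $|\cdot|'_j$. This proves (i) and (ii).

For (iii), let $\eta'$ and $\eta''$ run through the edges one and two steps beyond an edge $\eta$. We claim that
$$\max\|m\|_{\eta'}\leq C_*\,\|m\|_\eta^{1/(p+1)}\,\max\|m\|_{\eta''}^{p/(p+1)}$$
for a constant $C_*$. By $G$-invariance we may take $\eta=\eta_0$. The edges beyond $\eta_0$ define a direct summand of $\cM$, and of its dual, on the annulus $\rho_0\leq|u|\leq\rho_2$. The claim is the three circles inequality for this vector bundle.

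It follows that $|m|_j\leq C_*|m|_{j-1}^{1/(p+1)}|m|_{j+1}^{p/(p+1)}$. Let $C_j$ be the best constant in (iii) for a given $j$. Then $C_j\leq C_*^{(p+1)/p}C_{j-1}^{1/p}$, so the $C_j$ are bounded.
\end{proof}

\section{Bounded vectors}\label{sect-bounded}

\begin{para}
Let $N=M$ or $N=\check M$. We call $m\in N$ {\it bounded} if $\sup_\eta\|m\|_\eta<\infty$, the supremum being over all oriented edges. We say that $m$ {\it vanishes at infinity} if $\|m\|_\eta\to0$ as $\eta$ leaves finite sets. This means that $gm\to0$ as $g\to\infty$ modulo the centre. We call $m$ {\it punctual} if its support in ${\bf P}^1(\Qp)$ has at most one point.

A submodule of $N$ is {\it local} if it is stable under all $\Res_\eta$. The submodule generated by a punctual vector is local. If $M$ is local, then so is its annihilator $\check M$.
\end{para}

\begin{prop}\label{local}
A nonzero local submodule of $N$ contains an eigenvector for a Borel subgroup. Every such eigenvector in $N$ is punctual.
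\end{prop}
\begin{proof}
Let $N'$ be a nonzero local submodule, and let $N''=\Res_{\eta_0}N'$. Let $B$ be the completion of $N''$ for the norm $\|\cdot\|_{\eta_0}$. We have
$$N''=\bigoplus_{c=0}^{p-1}n(pc)\,aN'',\qquad |a^jm|_j=\|m\|_{\eta_0}\quad(m\in N'').$$
The second formula shows that $a$ is a compact operator on $B$.

Put $X_1=n(p)-1$ and $q=p^{\kappa-1}$. By (\ref{mult}), $X$ multiplies norms on $B$ by $\rho$. On $\gr B$ it acts as a nonzero multiple of $\bar u$, and $\gr B$ is torsion-free of finite rank over $\gr L[\bar X]$. So $XB$ is closed and of finite codimension. As $XB\subset X_1B$, the space $Q=B/X_1B$ is finite-dimensional.

We claim that $Q\neq0$. Since $X_1^q\equiv X\bmod p$, the operator $X_1^q$ multiplies norms by $\rho$. Likewise $aX_1^qa^{-1}=(n(p^2)-1)^q$ multiplies norms by $\rho^p$. If $Q=0$, every $m\in B$ can be written as $X_1^{qi}m_i$, for every $i$. Then $\|am\|\leq\|a\|\,\rho^{(p-1)i}\|m\|$ for all $i$. This would give $a=0$, which is absurd.

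The operator $a$ acts on $Q$, and it is surjective there by the first formula above. So the compact operator $a$ has a nonzero eigenvalue on $B$. By the second formula, the corresponding eigenvectors lie in the completion of $N''$ for every $|\cdot|_j$. Hence they lie in $N''$.

Take an eigenvalue of maximal absolute value. Its eigenspace is finite-dimensional. It is killed by $f$, because $afa^{-1}=p^{-1}f$. So it is fixed by an open subgroup of the lower unipotent group, which acts analytically on $B$. Conjugating by powers of $a$, we see that it is fixed by the whole lower unipotent group. The diagonal torus has an eigenvector in it. This proves the first assertion.

For the second, we may assume that $em=0$. By (\ref{mult}) we have $\|m\|_{\eta_0}=0$. The upper Borel subgroup is transitive on the edges pointing away from the end that it fixes. So $m$ is supported at that end.
\end{proof}

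\begin{para}\label{pask}
We recall two results of Pa\v{s}k\=unas, valid for $p\geq5$. Consider smooth representations of $G$ on torsion $o_L$-modules with a fixed central character. The irreducible ones are admissible (\cite{BL}, \cite{Br}). Let $\bar\pi$ be absolutely irreducible, and let $J$ be its injective envelope in the subcategory of locally finite representations.
\begin{itemize}
\item[(a)] $J$ is injective in the category of all smooth representations with this central character (\cite{Pas}, Cor.~5.18).
\item[(b)] A complete noetherian local $o_L$-algebra $R$ with finite residue field acts on $J$, and $J[\mathfrak m_R]$ has finite length (\cite{Pas}, \cite{PT}). Indeed, the endomorphism ring of the block is finite over a pseudodeformation ring.
\end{itemize}
\end{para}

\begin{prop}\label{unitary}
If $N$ contains a nonzero bounded vector, then there are an irreducible admissible unitary Banach representation $\Pi$ and a nonzero map of modules $(\Pi^\an)'\to N$.
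\end{prop}
\begin{proof}
The set $\cB=\{m:\sup_\eta\|m\|_\eta\leq1\}$ is a nonzero compact $G$-stable $o_L$-submodule of $N$. Its Pontryagin dual $T$ is a smooth divisible representation. The $G$-translates of the open submodule $\{m\in\cB:\|m\|_{\eta_0}\leq|\pi|\}$ have intersection $\pi\cB$. Hence $T[\pi]$ is finitely generated over $G$. It therefore has an irreducible quotient $\bar\pi$, to which we apply \ref{pask}.

Form the compact $R$-module
$${\sf M}=\varprojlim_i\ \Hom_G(T[\pi^i],J)^\vee,$$
with transition maps induced by multiplication by $\pi$. By (a), it is flat over $o_L$, and its reduction modulo $\pi$ is $\Hom_G(T[\pi],J)^\vee$. By (b), the quotient
$${\sf M}/\mathfrak m_R{\sf M}=\Hom_G(T[\pi],J[\mathfrak m_R])^\vee$$
is finite, and it is nonzero. So ${\sf M}$ is finitely generated over $R$, and ${\sf M}[1/p]\neq0$.

Choose a maximal ideal of $R[1/p]$ in its support, with preimage $\mathfrak p\subset R$. Then $R/\mathfrak p$ is finite over $o_L$. There is a nonzero element of
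$$\Hom^{\rm cont}_{o_L}({\sf M},o_L)=\Hom_G(T,J)$$
which is killed by $\mathfrak p$. Dually, we obtain a nonzero map $J[\mathfrak p]^\vee\to\cB$. The reduction of its source modulo $\pi$ has finite length, by (b). After inverting $p$, the image is therefore the dual of an admissible unitary Banach representation of finite length. Let $\Pi$ be an irreducible quotient of that representation. The resulting map $\Pi'\to N$ extends to $(\Pi^\an)'=D(K)\otimes_{o_L[[K]]}\Pi'$ (\cite{ST2}, Thm.~7.1).
\end{proof}

\begin{lemma}\label{inward}
Suppose that $N$ has no nonzero punctual vector. Let $I_j(m)$ be the maximum of $\|m\|_\eta$ over the inward edges starting at distance $j$ from $v_0$. There are constants $i$ and $C$ such that, for all $j\geq i$ and $m\in N$,
$$I_j(m)\leq\max\Big(\tfrac12\max_{0<l<i}I_{j-l}(m),\ C\max_{|l-j|\leq i}|m|_l\Big).$$
In particular, if $|m|_j\to0$, then $m$ vanishes at infinity.
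\end{lemma}
\begin{proof}
Let $\eta_0,\eta_1,\ldots$ be a geodesic ray starting at $v_0$. We claim that, for some $i$,
$$\|m\|_{\eta_0}\leq\max\Big(\tfrac12\max_{0<l<i}\|m\|_{\eta_l},\ i\max_\eta\|m\|_\eta\Big),$$
where $\eta$ runs through the edges of $E_0\cup\dots\cup E_{i-1}$ which are not on the ray. Otherwise choose a counterexample $m_i$ for each $i$, normalized by $|\pi|<\|m_i\|_{\eta_0}\leq1$. This sequence is bounded in $N$. Any limit point is nonzero, and it has $\|m\|_\eta=0$ for every outward edge off the ray. Such a vector is punctual, which proves the claim.

The group $G$ is transitive on geodesic segments of a given length. Apply the claim to the segment which starts with a given inward edge and runs towards $v_0$. The edges $\eta$ then become outward edges, and the inequality of the lemma follows.
\end{proof}

\begin{thm}\label{dichotomy}
Suppose that $N$ has no nonzero vector which is bounded or punctual. Then $\check N$ has a nonzero vector which is punctual or vanishes at infinity.
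\end{thm}
\begin{proof}
In this proof, $C$ denotes varying constants which are independent of the indices and of the vectors.

{\it Step 1: exponential growth in $N$.} There is an $i$ such that
$$\|m\|_\eta\leq\tfrac12\max\{\|m\|_{\eta'}:\eta'\text{ within distance }i\text{ of }\eta\}$$
for all $m$ and $\eta$. Indeed, we may take $\eta=\eta_0$, and a limit point of normalized counterexamples would be a nonzero bounded vector.

Put $F_j=\max_{l\leq j}|m|_l$. By Lemma \ref{inward}, there is an $i'$ such that $\|m\|_\eta\leq CF_{j+i'}$ for all edges within distance $j$ of $v_0$. Iterating the displayed inequality, we find an $i''$ with $F_j\leq\frac12F_{j+i''}$ for all $j$. Hence the maximum defining $F_{j+i''}$ is attained at some $l>j$. By Proposition \ref{uniform}(iii), it follows that $F_j\leq C|m|_j$. So there is a $\theta<1$ such that
\begin{equation}\label{growth}
|m|_j\leq C\theta^{\,l-j}|m|_l\qquad\text{for }j\leq l.
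\end{equation}
By density, this holds for all $m\in N_l$.

{\it Step 2: approximation in $\check N$.} Let $\check m\in\check N_j$ and $l=j+n$. Choose dual bases $(m_i)$ and $(\check m_i)$ at level $l$, as in Proposition \ref{uniform}(ii). Then $\check m=\sum\phi_i\check m_i$ with $\phi_i=\langle\check m,m_i\rangle\in\cO_j$. By (\ref{growth}),
$$|\phi_i|_j\,|\check m_i|_l\leq C\theta^n|\check m|_j .$$
Let $\phi_i'$ be the part of $\phi_i$ of degree less than $p^j$ in $u$. Then
$$|\phi_i'|_l\leq\rho^{-1}|\phi_i|_j,\qquad |\phi_i-\phi_i'|_{j'}\leq\rho^{\,p^{j-j'}-1}|\phi_i|_j\quad(j'\leq j).$$
Put $\check m'=\sum\phi_i'\check m_i\in\check N_l$, and fix $n$ sufficiently large. We obtain
\begin{equation}\label{approx}
|\check m'|_{j+n}\leq\tfrac12|\check m|_j,\qquad |\check m-\check m'|_{j'}\leq\delta_{j-j'}\,|\check m|_j\quad(j'\leq j).
\end{equation}
Here $\delta_i=C\rho^{\,p^i}C_1^{\,i+n}$, with $C_1$ the constant of Proposition \ref{uniform}(iii). In particular, $\delta_i\to0$.

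{\it Step 3: passage to the limit.} Start with some $\check m\in\check N_j$, and iterate $\check m\mapsto\check m'$. By (\ref{approx}) and Proposition \ref{uniform}(iii), the sequence converges to an element $\check m_\infty\in\check N$. It satisfies $|\check m_\infty|_l\to0$ and
$$|\check m_\infty-\check m|_0\leq\sup_{i\geq j}\delta_i\cdot|\check m|_j .$$

It remains to make $\check m_\infty$ nonzero. Expand a fixed nonzero element of $\check N$ in the bases of level $j$. This gives
$$1\leq C\max_i|m_i|_0|\check m_i|_0\leq C\max_i|m_i|_j|\check m_i|_0,$$
where the second inequality is (\ref{growth}). So some $\check m=\check m_i$ satisfies $|\check m|_j\leq C|\check m|_0$. For large $j$, this choice gives $\check m_\infty\neq0$.

If $\check N$ has no nonzero punctual vector, then $\check m_\infty$ vanishes at infinity by Lemma \ref{inward}.
\end{proof}

\section{The classification}\label{sect-final}

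\begin{para}\label{facts}
We use the following known results, each up to a finite extension of $L$. Here $\Pi$ is an irreducible admissible unitary Banach representation of $G$.
\begin{itemize}
\item[(a)] A locally analytic principal series has finite length and dimension one. Each constituent either has dimension zero or is itself an irreducible principal series (\cite{ST1}, \S6; \cite{SS}).
\item[(b)] Either $\Pi$ is a subquotient of a unitary continuous principal series, or $\Pi=\Pi(\sigma)$ with $\sigma$ absolutely irreducible (\cite{Pas}; \cite{CDP}, Thm.~1.1). In the first case, and also when $\sigma$ is trianguline, $\Pi^\an$ has finite length and its constituents are constituents of principal series (\cite{Co2}, \cite{LXZ}).
\item[(c)] If $\sigma$ is not trianguline, then $\Pi^\alg$ is zero or irreducible, and $\Pi^\an/\Pi^\alg$ is irreducible (\cite{Co4}). This quotient has dimension one (\cite{DPS}).
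\item[(d)] $\Pi$ is the universal unitary completion of $\Pi^\an$ (\cite{CD}).
\end{itemize}

Call an irreducible module {\it listed} if it is a constituent of the dual of a principal series, or of some $(\Pi^\an)'$. By (a)--(c), it suffices for Theorem \ref{main} to show that $M$ is listed.

An eigenvector for a Borel subgroup in $N$ gives a nonzero map from the dual of a principal series to $N$. So Propositions \ref{local} and \ref{unitary} imply:
\begin{itemize}
\item[$(*)$] If $N$ has a nonzero vector which is bounded or punctual, then $N$ has a listed irreducible submodule.
\end{itemize}
Such a submodule has dimension one. Indeed, its dimension is at most one by (a)--(c). If the dimension were zero, a polynomial in $\log\gamma$ would kill it, whereas $N$ is torsion-free over $\cO$. All our constructions therefore apply to this submodule. We carry them out with subgroups $H$ of one fixed torus, and we note that shrinking $H$ does not change $\bD$.
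\end{para}

\begin{lemma}\label{bidual}
Let $M_1\subset\check M$ be an irreducible submodule of dimension one. Then $M$ embeds in $\check M_1$. Moreover, $M_1$ is the only such submodule of $\check M$.
\end{lemma}
\begin{proof}
The inclusion extends to an $\cR$-linear map $\Phi:\cR\otimes M_1\to\cR\otimes\check M$. By (\ref{semilinear}), it commutes with $\frg$. For $g\in G$, the map $\Psi=g^{-1}\Phi g-\Phi$ also commutes with $\frg$, and it vanishes on $M_1$. For $m\in M_1$, we have $(\log\gamma)^iu^{-i}m\in M_1$. Hence $(\log\gamma)^i\Psi(u^{-i}m)=0$, and so $\Psi(u^{-i}m)=0$. These elements are dense, so $\Phi$ is $G$-equivariant.

The transpose of $\Phi$ restricts to a nonzero $G$-map $M\to\check M_1$, which is injective by irreducibility. Comparing ranks over $\cO$, we see that $M_1$ has full rank in $\check M$. Any two submodules of full rank meet, which proves the uniqueness.
\end{proof}

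\begin{lemma}\label{nodecay}
If $\Pi$ is an irreducible admissible unitary Banach representation, then no nonzero $m\in(\Pi^\an)'$ satisfies $gm\to0$ as $g\to\infty$ modulo the centre.
\end{lemma}
\begin{proof}
Suppose that $m$ does. Then $\xi\mapsto\sup_g|m(g\xi)|$ is a continuous invariant seminorm on $\Pi^\an$. By \ref{facts}(d), matrix coefficients define a nonzero bounded $G$-map from $\Pi$ to the functions on $G$ which vanish at infinity modulo the centre. Normalize this map and reduce it modulo $\pi$. We obtain a nonzero admissible representation $\tau$ consisting of $\bbF$-valued functions with compact support modulo the centre.

Let $0\neq\phi\in\tau$, and let $K_1$ be the first congruence subgroup of $K$. For every $j$, the $K_1$-representation generated by $a^j\phi$ contains a nonzero invariant vector, because $K_1$ is pro-$p$. The supports of these vectors leave every set which is compact modulo the centre. So $\tau^{K_1}$ is infinite-dimensional, a contradiction.
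\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $M$ is not listed. By $(*)$, it has no nonzero bounded or punctual vector. By Theorem \ref{dichotomy} and $(*)$, the module $\check M$ has an irreducible submodule $M_1$ of dimension one.

By Lemma \ref{bidual}, $M$ embeds in $\check M_1$. By the same lemma, applied to $M_1$ in place of $M$, the image is the only irreducible submodule of dimension one in $\check M_1$. So $(*)$ shows that $\check M_1$ has no nonzero bounded or punctual vector.

The module $M_1$ has no nonzero punctual vector either. Otherwise it would be local, by irreducibility. Then $\check M_1$ would be local, and it would contain a nonzero punctual vector by Proposition \ref{local}.

Theorem \ref{dichotomy}, applied with $N=\check M_1$, now gives a nonzero $m\in M_1$ which vanishes at infinity. By Proposition \ref{unitary}, the representation $V_1$ dual to $M_1$ embeds in $\Pi^\an$ for some irreducible admissible unitary $\Pi$.

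The representation $V_1$ is not a principal series. Indeed, the dual of a principal series contains an eigenvector for a Borel subgroup, and this vector would be punctual. By \ref{facts}(a)--(c), it follows that $\Pi=\Pi(\sigma)$ with $\sigma$ not trianguline, and that $\Pi^\an=V_1\oplus\Pi^\alg$. Thus $m$ may be regarded as an element of $(\Pi^\an)'$, contradicting Lemma \ref{nodecay}.
\end{proof}

\end{document}
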